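# Baxter's colouring formula and the number of interlacing triangular arrays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Baxter's formula for the growth rate of proper $q$-colourings of the triangular lattice, for every integer $q\ge4$. We also determine the growth rate of interlacing triangular arrays of every rank, and prove Sutherland's formula for the ground state energy of the $SU(m)$ chain. We extend the Gaetz–Gao correspondence between colourings, puzzles and arrays, and count the puzzles by a maximum principle. No Bethe ansatz is used.

## 1. Results

Let $G_{M,N}$ be an $M\times N$ parallelogram in the triangular lattice, and let $\chi(G,q)$ count the proper $q$-colourings of a graph $G$. Put
$$W(4)=\frac{3\,\Gamma(1/3)^3}{4\pi^2}=1.46099\ldots$$
For $q>4$, write $q=2-x-x^{-1}$ with $-1<x<0$, and put
$$W(q)=-\frac1x\prod_{j\ge1}\frac{(1-x^{6j-3})(1-x^{6j-2})^2(1-x^{6j-1})}{(1-x^{6j-5})(1-x^{6j-4})(1-x^{6j})(1-x^{6j+1})}.$$

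**Theorem 1.** For every integer $q\ge4$,
$$\log\chi(G_{M,N},q)=MN\log W(q)+O_q(M+N).$$

Let $\mathcal T_{m,n}$ be the set of interlacing triangular arrays of rank $m$ and height $n$, introduced by Aggarwal, Borodin and Wheeler [1]. The definition is recalled in §5.

**Theorem 2.** For every $m\ge3$,
$$\log|\mathcal T_{m,n}|=\frac{n^2}{2}\log\frac{m\,\Gamma(1/m)^m}{(2\pi)^{m-1}}+O_m(n^{3/2}\log n).$$

Let $P$ denote the flip of two tensor factors, and let $\psi=\Gamma'/\Gamma$.

**Theorem 3.** Let $m\ge2$, and let $E_N$ be the least eigenvalue of $\sum_{j=1}^NP_{j,j+1}$ on $(\mathbb C^m)^{\otimes(N+1)}$. Put $\eta_m=1-\frac2m(\psi(1)-\psi(1/m))$. Then, for every $N\ge1$,
$$N\eta_m-\tfrac2m\log m\le E_N\le N\eta_m.$$

### Previous results

Baxter obtained $W(4)$ in 1970 [2] and $W(q)$ in 1986 [3]. Sutherland obtained $\eta_m$ in 1975 [16]. These Bethe ansatz derivations assume which solution of the Bethe equations is dominant, and that its roots have a limiting density.

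Such assumptions have been justified for the six-vertex model [7, 13], which includes the limit in Theorem 3 for $m=2$. In higher rank they are taken as hypotheses; see the discussion in [14]. Jacobsen [11] verified the series of $W(q)$ through order 40. The rigorous estimates we know for the colouring constant are non-matching bounds, such as the lower bound $(q-2)^2/(q-1)$; see [6].

Gaetz and Gao [9] gave bijections between rank-3 arrays, puzzles and 4-colourings. Blitvić and Petrov [5] enumerated the arrays of height 2, and record that the enumerative behaviour in general rank is open.

### What is new

To our knowledge, Theorem 1 is the first proof of Baxter's formula, and Theorem 3 is the first proof of Sutherland's formula for $m\ge3$. We know of no earlier prediction of the constant in Theorem 2 for general $m$.

Our starting point is the idea of [9]: a colouring is a puzzle, slicing a puzzle gives interlacing rows, and an array of high rank can be split into triangles. We extend it to weighted puzzles for $q\ge5$ (§3), to set-valued puzzles (§4), and to an asymptotic splitting lemma for unrestricted arrays (§5).

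The analytic step (§2) makes the inversion relation heuristic [15] rigorous for these models. Unitarity and crossing symmetry bound the free energy above by a harmonic function. A counting argument modulo a prime shows that the bound is attained somewhere, and subharmonicity then forces equality everywhere. The cyclic symmetry used in that argument is known in the six-vertex setting [4].

## 2. A criterion for the free energy

All spaces are finite-dimensional Hilbert spaces with given orthonormal bases. We write $\|\cdot\|$ for the operator norm and $L^t$ for transposition in the second tensor factor.

For $L\in\operatorname{End}(V_0\otimes V)$, define an operator on $V_0^{\otimes M}\otimes V^{\otimes N}$ by
$$Z_{M,N}(L)=C_N\cdots C_1,\qquad C_j=L_{Mj}\cdots L_{1j}.$$
Here $L_{ij}$ acts on the $i$th copy of $V_0$ and the $j$th copy of $V$. The entries of $Z_{M,N}(L)$ are the partition functions of an $M\times N$ grid with vertex weights $L$ and prescribed boundary labels. Its norm is submultiplicative in each of $M$ and $N$, so
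$$f(L):=\inf_{M,N}\frac{\log\|Z_{M,N}(L)\|}{MN}=\lim_{M,N\to\infty}\frac{\log\|Z_{M,N}(L)\|}{MN}.$$
We use three facts.

**(F1)** The function $f$ is upper semicontinuous. If $L(y)$ is holomorphic, then $\log\|Z_{M,N}(L(y))\|$ is subharmonic. So is $f(L(y))$, allowing the constant $-\infty$, because it is a decreasing limit along $M=N=2^j$.

**(F2)** Transposing one factor of $L$, or conjugating one factor by a fixed matrix, changes $\log\|Z_{M,N}\|$ by $O(M+N)$, uniformly in $L$. The same holds for exchanging the factors, with $M,N$ interchanged. Indeed, conjugations cancel on interior edges, and the other operations only rearrange the $e^{O(M+N)}$ entries.

**(F3)** Suppose that $h$ is harmonic on a connected open set and that
$$\log\|Z_{M,N}(L(y))\|\le MN\,h(y)+O(M+N)\tag{1}$$
there. If $f(L(y))=h(y)$ at one point, then this holds everywhere, by the strong maximum principle. Since $f$ is an infimum, (1) is then an equality.

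The next lemma supplies the point of equality. Let $R(y)\in\operatorname{End}(V\otimes V)$ be a polynomial satisfying the Yang–Baxter equation
$$R_{12}(y)R_{13}(yy')R_{23}(y')=R_{23}(y')R_{13}(yy')R_{12}(y).\tag{2}$$
Assume that $R(1)$ is a multiple of $P$, and that $R$ conserves an additive weight assigned to the basis vectors.

Let $\mathcal L$ be either the list $(R)$ or a list $(R,R')$. In the second case, $R'(y)$ is a polynomial proportional to $(R(y/c)^{-1})^t$ for some constant $c$. Assume that on $|y|=1$ each $L\in\mathcal L$ is a scalar $\rho_L(y)>0$ times a unitary. For $R'$ we allow a fixed conjugation of the second factor first.

For a prime $p$ and $\omega=e^{2\pi i/p}$, take $p$ copies of $V$, called sites, for each $L\in\mathcal L$. Put
$$T(y)=\operatorname{tr}_0\prod_{L\in\mathcal L}\prod_{j=1}^pL_{0,(L,j)}(\omega^jy).$$
Count weights negatively on the sites of $R'$. Then $T(y)$ preserves the subspace $\mathcal E_p$ of total weight zero. Write $\langle\cdot\rangle_r$ for the mean over $|y|=r$.

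**Lemma 4.** Let $0<v<1$. Suppose that the degrees of the members of $\mathcal L$ sum to 2, and that for large primes $p$:

- (a) $p\nmid\dim\mathcal E_p$;
- (b) $\prod_L\prod_j\rho_L(\omega^j)=1+o(1)$;
- (c) on $\mathcal E_p$, the coefficients of $y^0$ and $y^{2p}$ in $T(y)$ have norm $O(v^p)$.

Then $\sum_{L\in\mathcal L}\langle f(L(y))\rangle_r\ge\log r$ for $v<r<1$.

*Proof.* We first record three standard properties of $T$.

First, the operators $T(y)$ commute. Indeed, by (2), conjugation by $R_{00'}(y/y')$ exchanges two rows site by site. For sites of $R'$, invert (2) and transpose the site.

Second, $T(\omega y)$ is similar to $T(y)$ on $\mathcal E_p$. By (2), the parameters of two adjacent sites of $R$ are exchanged by conjugation with an invertible, weight-preserving matrix $PR(\omega^j)$. Inverting and transposing gives the same statement for $R'$. Replacing $y$ by $\omega y$ just permutes the parameters within each group of sites.

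Third, every eigenvalue of $T(1)$ has modulus equal to the product in (b). One factor of $T(1)$ is a multiple of $P_{0s}$. If $X$ and $Y$ involve disjoint sets of sites other than $s$, then $\operatorname{tr}_0(X_0P_{0s}Y_0)=Y_sX_s$. So $T(1)$ is similar to the product in (b) times a unitary.

Simultaneous triangularisation on $\mathcal E_p$ gives $\det(\lambda-T(y))=\prod_i(\lambda-t_i(y))$ with polynomials $t_i$. The substitution $y\mapsto\omega y$ permutes this multiset of polynomials. By (a), it fixes one of them, which must have the form
$$t(y)=\alpha+\beta y^p+\gamma y^{2p}.$$
By (c), $\alpha,\gamma=O(v^p)$. By (b), $|\beta|\to1$. Hence $|t(r)|\ge r^p/2$ for large $p$.

Fix $M,N$ and $\delta>0$. The operator $T(r)^M$ is a partial trace of an inhomogeneous grid with $M$ rows. The norm of that grid is therefore at least $(\dim V)^{-M}|t(r)|^M$.

Cut each group of $p$ columns into blocks of $N$, leaving fewer than $N$ over. For large $p$, a block starting at parameter $y$ has norm at most $\|Z_{M,N}(L(y))\|+\delta$, by uniform continuity. Take logarithms, divide by $Mp$, and let $p\to\infty$. The Riemann sums converge and give
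$$\log r\le\frac1{MN}\sum_L\big\langle\log(\|Z_{M,N}(L(y))\|+\delta)\big\rangle_r.$$
Now let $\delta\downarrow0$ and then $M=N=2^j\to\infty$, using monotone convergence. ∎

## 3. Proof of Theorem 1 for $q\ge5$

### Colourings as weighted puzzles

Write $x=-v^2$ with $0<v<1$, so that $q=(v+v^{-1})^2$. Let $V$ have basis $e_{-1},e_0,e_1$, where $e_i$ has weight $i$. Omitting tensor signs, put $\epsilon=\sum_iv^ie_ie_{-i}$ and define $\iota:V\to V\otimes V$ by
$$\begin{aligned}\iota e_1&=v^{-1}e_0e_1-v\,e_1e_0,\\ \iota e_0&=e_1e_{-1}-e_{-1}e_1+(v^{-1}-v)e_0e_0,\\ \iota e_{-1}&=v^{-1}e_{-1}e_0-v\,e_0e_{-1}.\end{aligned}$$
The seven coefficients are weights of triangular puzzle pieces. Six correspond to the pieces of [9], and the seventh vanishes at $q=4$.

Put $E=\epsilon\epsilon^*$ and $I=\iota\iota^*$. The quarter turn of $X\in\operatorname{End}(V\otimes V)$ is
$$\operatorname{rot}X=(\epsilon^*\otimes1\otimes1)(1\otimes X\otimes1)(1\otimes1\otimes\epsilon).$$
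Direct calculation gives the zigzag identities for $\epsilon$, together with
$$(\iota\otimes1)\epsilon=(1\otimes\iota)\epsilon,\qquad \iota^*=(\epsilon^*\otimes1)(1\otimes\iota).$$
These tensors therefore define an isotopy invariant of plane trivalent graphs. One also computes
$$\epsilon^*\epsilon=q-1,\qquad\epsilon^*\iota=0,\qquad\iota^*\iota=q-2,\qquad\operatorname{rot}I=I+E-1.\tag{3}$$
These are the relations of the chromatic algebra [8]. They determine the value of every closed graph, since the last relation allows any face to be shrunk. By deletion–contraction, that value is $q^{-1}$ times the chromatic polynomial of the dual graph.

Up to a permutation of tensor factors, $Z=Z_{M,N}(PI)$ is the operator of the trivalent graph dual to $G_{M,N}$. Close up $Z^*Z$ with nested arcs. The resulting graph is dual to two copies of $G_{M,N}$ glued along their boundaries. Hence
$$q\operatorname{tr}\big(Z^*Z\,\operatorname{diag}(v^{-2},1,v^2)^{\otimes(M+N)}\big)=\sum_\sigma c_\sigma^2,$$
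where $c_\sigma$ counts the colourings of $G_{M,N}$ with boundary colouring $\sigma$. There are $e^{O(M+N)}$ choices of $\sigma$, so
$$\log\chi(G_{M,N},q)=\log\|Z_{M,N}(PI)\|+O(M+N).\tag{4}$$

### The spectral parameter

Let $R=P\check R$, where
$$\check R(y)=(y-x^2)(y-x^3)+x(y-1)(y-x^3)I+x(1+x)(y-1)(y-x^2)E.$$
This is the Izergin–Korepin solution of (2). To identify it in this form, put $G=v^{-2}-I-(1-v^2)E$. By [8], $G$ and $E$ satisfy the Birman–Murakami–Wenzl relations with parameters $(v^{-2},v^4)$. Moreover,
$$\frac{\check R(y)}{v^2(y-1)(y-x^3)}=G+\frac{v^{-2}-v^2}{y-1}+\frac{v^{-2}-v^2}{1+v^{-6}y}E.$$
This is the Baxterised element of that algebra, which satisfies the braid form of (2) [10, §2].

By (3), $E/(q-1)$ and $I/(q-2)$ are orthogonal projections with orthogonal ranges. On these two ranges and on their common complement, $\check R(y)$ acts by
$$(y-x^2)(1-x^3y),\qquad(1-x^2y)(y-x^3),\qquad(y-x^2)(y-x^3).\tag{5}$$
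So on $|y|=1$ it is $\rho_R(y)=|y-x^2||y-x^3|$ times a unitary. Since rotation exchanges $1$ and $E$, (3) also gives
$$\operatorname{rot}\check R(y)=y^2x^{-3}\check R(x^3/y).\tag{6}$$

### The upper bound

Define
$$g(y)=\prod_{j\ge0}\frac{(1-x^{6j+2}y)(1-x^{6j+3}y)}{(1-x^{6j+5}y)(1-x^{6j+6}y)},\qquad\kappa(y)=y\,g(y)\,g(x^3/y).$$
The function $h=\log|\kappa|$ is harmonic on the annulus $|x|^3\le|y|\le1$, and $\langle h\rangle_r=\log r$. Since $g(y)g(x^3y)=(1-x^2y)(1-x^3y)$, we have $|\kappa|=\rho_R$ on $|y|=1$. Thus (1) holds for $R$ on the outer circle.

For the inner circle, note that
$$\langle e_ce_d|\operatorname{rot}X|e_ae_b\rangle=v^{a-d}\langle e_{-a}e_c|X|e_be_{-d}\rangle.$$
So $P\operatorname{rot}X$ arises from $PX$ by the operations in (F2). Since $\kappa(y)=y^2x^{-3}\kappa(x^3/y)$, equation (6) gives (1) on the inner circle. The maximum principle gives (1) throughout the annulus.

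### Equality

Apply Lemma 4 with $\mathcal L=(R)$.

(a) Cyclic rotation fixes exactly one word of length $p$ and weight zero. So $\dim\mathcal E_p\equiv1\pmod p$.

(b) The product equals $|1-x^{2p}||1-x^{3p}|$.

(c) By (5), $\|R(0)\|=v^4$, so $\|T(0)\|\le3v^{4p}$. The leading coefficient of $R$ is $P(1+xI+x(1+x)E)$. It sends $e_ie_j$ to $v^{2-2ij}e_ie_j$ plus terms with smaller first index. Hence the leading coefficient of $T$ acts on $\mathcal E_p$ as a scalar of modulus $3v^{2p}$.

It follows that $\langle f(R(y))-h(y)\rangle_r\ge0$ for $v<r<1$. The integrand is nonpositive, so it vanishes somewhere, and (F3) applies.

At the interior point $y=x^2$ we have $R(x^2)=|x|^3(1-x)(1-x^2)PI$. Finally,
$$\frac{\kappa(x^2)}{|x|^3(1-x)(1-x^2)}=-\frac{g(x)g(x^2)}{x(1-x)(1-x^2)}=W(q).$$
Together with (4), this proves Theorem 1 for $q\ge5$. ∎

## 4. Set-valued puzzles

Fix $m\ge2$ and write $[m]=\{1,\dots,m\}$. From now on, implicit constants may depend on $m$.

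For $0\le k\le m-1$, a **$k$-puzzle** labels the edges of a region of the triangular lattice by subsets of $[m]$. The three edge directions carry sets of sizes $1$, $k$ and $k+1$. On each face, the third label must be the disjoint union of the first two. Let $p_k(n)$ count the $k$-puzzles on a triangle of side $n$.

**Proposition 5.** We have $\log p_k(n)=\frac12n^2\log w_k+O(n^{3/2})$, where
$$w_k=\frac{\Gamma(1/m)}{\Gamma(\frac{k+1}m)\,\Gamma(1-\frac km)}.$$

For $k=0$ and $k=m-1$ we have $p_k(n)=m^n$ and $w_k=1$. The other cases are proved below.

### The upper bound

Let $1\le k\le m-1$. Let $V_0$ have the $k$-subsets of $[m]$ as its basis, and let $V=\mathbb C^m$. Define matrices indexed by pairs $(S,a),(S',b)$ as follows.

- $A$ has entry 1 if $a\notin S$, $b\notin S'$ and $S\cup a=S'\cup b$, and 0 otherwise.
- $B$ has entry 1 if $a\in S$, $b\in S'$ and $S\setminus a=S'\setminus b$, and 0 otherwise.
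- $D$ is diagonal, with entry $1$ if $a\notin S$ and $-1$ if $a\in S$.

Put $L_k(z)=A+zD$. Either partial transpose of $L_k(z)$ equals $B+(z+1)D$.

The nonzero blocks of $A$ and $B$ are all-ones matrices of sizes $k+1$ and $m-k+1$ respectively. So $L_k(z)$ is normal, with eigenvalues $\pm z$ and $z+k+1$. Its partial transpose is normal, with eigenvalues $\pm(z+1)$ and $m-k-z$. Consider the strip
$$\Omega_k=\Big\{-\frac{k+1}2<\operatorname{Re}z<\frac{m-k-1}2\Big\}.$$
On its left boundary, $L_k(z)$ is $|z|$ times a unitary. On its right boundary, the partial transpose is $|z+1|$ times a unitary.

The function
$$\kappa_k(z)=m\,\frac{\Gamma(1+\frac{z+1}m)\,\Gamma(1-\frac zm)}{\Gamma(\frac{z+k+1}m)\,\Gamma(1-\frac{z+k}m)}$$
has no zeros or poles in the closed strip, and $|\kappa_k(z)|\asymp1+|z|$ there by Stirling's formula. It satisfies
$$\kappa_k(z)\kappa_k(-k-1-z)=-z(z+k+1),$$
$$\kappa_k(z)\kappa_k(m-k-1-z)=(z+1)(m-k-z).$$
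Hence $|\kappa_k|$ equals $|z|$ on the left boundary and $|z+1|$ on the right.

Transposing a factor of dimension $d$ increases the norm by a factor of at most $d$. The maximum principle for subharmonic functions bounded above on a strip now gives
$$\log\|Z_{M,N}(L_k(z))\|\le MN\log|\kappa_k(z)|+M\,\frac{2\operatorname{Re}z+k+1}{m}\log\binom mk.\tag{7}$$

**Lemma 6.** On $\Omega_k$ we have $f(L_k(z))=\log|\kappa_k(z)|$.

*Proof.* We treat $k=1$ by deformation and then induct on $k$.

**Step 1: a deformation.** For $0<v<1$, let $R(y)$ be the standard trigonometric solution of (2) [12]:
$$R(y)e_ae_a=(y-v^2)e_ae_a,$$
$$R(y)e_ae_b=v(1-y)e_ae_b+(1-v^2)y^{\mathbf 1_{a>b}}e_be_a\qquad(a\ne b).$$
It conserves the content of a word. We have $PR(y)=y-v^2+v(1-y)U$, where $U$ is real symmetric with eigenvalues $0$ and $v+v^{-1}$. So on $|y|=1$, $R(y)$ is $|y-v^2|$ times a unitary.

The partial transpose $R(y)^t$ acts by $v(1-y)$ on $e_ae_b$ for $a\neq b$. On the span of the vectors $e_ae_a$, let $C$ send $e_ae_a$ to $e_{a+1}e_{a+1}$ for $a<m$, and $e_me_m$ to $ye_1e_1$. Then $C^m=y$, and on this span
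$$R(y)^t=y-v^2+(1-v^2)\sum_{j=1}^{m-1}C^j=(1-y)(C-v^2)(1-C)^{-1}.$$
When $|y|=v^m$, conjugation of either factor by $\operatorname{diag}(v^a)$ makes $C/v$ unitary. Also $|\zeta-v^2|=v|1-\zeta|$ whenever $|\zeta|=v$. So this conjugation makes $R(y)^t$ equal to $v|1-y|$ times a unitary.

Let $h$ be the harmonic function on $v^m<|y|<1$ with boundary values $\log|y-v^2|$ on the outer circle and $\log(v|1-y|)$ on the inner circle. By (F2) and the maximum principle, (1) holds for $R$ and $h$. Circle means of $h$ are affine in $\log r$, so $\langle h\rangle_r=\frac1m\log r$.

**Step 2: equality for the deformation.** Apply Lemma 4 to $(R,R')$, where
$$R'(y)=v^{-1}y\,\big(PR(v^m/y)P\big)^t.$$
This has the required form because $R(y)^{-1}$ is proportional to $PR(1/y)P$. By Step 1, $\rho_{R'}(y)=|y-v^m|$.

(a) The space $\mathcal E_p$ is spanned by the pairs of words with equal content. Simultaneous rotation fixes exactly $m$ pairs, so $\dim\mathcal E_p\equiv m\pmod p$.

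(b) The product equals $(1-v^{2p})(1-v^{mp})$.

(c) The leading coefficients of $R$ and $R'$ never increase the first index, and their constant terms never decrease it. So only diagonal entries contribute to the extreme coefficients of $T$. For equal and unequal indices respectively, these entries are
$$R:\quad y-v^2,\ \ v(1-y);\qquad\qquad R':\quad v^{m-1}-vy,\ \ y-v^m.$$
For two words with equal content, each of the $m$ terms of the trace has leading coefficient of modulus $v^p$ and constant term of modulus $v^{(m+1)p}$.

By (F2), $f(R'(y))=\log|y/v|+f(R(v^m/y))$. Lemma 4 therefore gives
$$\langle f(R)\rangle_r+\langle f(R)\rangle_{v^m/r}\ge\log v=\langle h\rangle_r+\langle h\rangle_{v^m/r}.$$
So $f(R(y))=h(y)$ somewhere, and hence throughout the annulus by (F3).

**Step 3: the limit $v\to1$.** Put $y=v^{2z+2}$. Then $R(y)/(1-v^2)\to L_1(z)$.

The function $h(v^{2z+2})-\log(1-v^2)$ is bounded and harmonic on $\Omega_1$. Its boundary values converge pointwise to those of $\log|\kappa_1|$. They are $O(\log(2+|z|))$, uniformly for $v\ge1/2$. The Poisson kernel of a strip decays exponentially, so by dominated convergence the function tends to $\log|\kappa_1(z)|$.

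Upper semicontinuity of $f$ gives $f(L_1(z))\ge\log|\kappa_1(z)|$. The reverse inequality follows from (7).

**Step 4: induction on $k$.** Let $1\le k\le m-2$. Pair the faces of a $k$-puzzle into rhombi across the edges of size $k+1$. This gives the vertex model with weights $L_k(0)=A$.

Pairing instead across the edges of size $k$ gives the weights $L_{k+1}(-1)$. Indeed, its entry at $(S,a),(S',b)$ is 1 exactly when $b\in S$, $a\in S'$ and $S\setminus b=S'\setminus a$, and is 0 otherwise.

For either pairing, the number of puzzles on a parallelogram is the sum of the entries of $Z_{M,N}$. This sum is $\|Z_{M,N}\|e^{O(M+N)}$. An $n\times n$ rhombus consists of two triangles related by a half turn, so it carries at most $p_k(n)^2$ puzzles. Conversely, a triangle of side $n$ can be tiled by $s\times s$ rhombi, apart from $O(ns)$ edges. Therefore
$$f(L_k(0))=\lim_{n\to\infty}2n^{-2}\log p_k(n)=f(L_{k+1}(-1)).$$
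Now $0\in\Omega_k$, $-1\in\Omega_{k+1}$ and $\kappa_k(0)=w_k=\kappa_{k+1}(-1)$. By (7) and (F3), the lemma for $k$ implies the lemma for $k+1$. ∎

**Proof of Proposition 5.** For $1\le k\le m-2$, Lemma 6 and (7) show that an $M\times N$ parallelogram of the first kind carries $w_k^{MN}e^{O(M+N)}$ puzzles. Use the two comparisons in Step 4 with $s=\lceil\sqrt n\rceil$. ∎

**Proof of Theorem 1 for $q=4$.** Take $m=3$ and $k=1$, and replace each 2-set by its complement. A puzzle then labels the three edges of each face differently.

Identify the four colours with $(\mathbb Z/2)^2$ and label each edge by the difference of its endpoints. This is Tait's four-to-one map from colourings onto puzzles, as in [9]. Finally, $w_1=\Gamma(1/3)/\Gamma(2/3)^2=W(4)$. ∎

**Proof of Theorem 3.** Up to a permutation of factors, $Z_{1,N}(L_1(-1+\varepsilon))$ is a product of copies of $PL_1(-1+\varepsilon)$ on consecutive pairs of factors. Conjugating by the diagonal sign $(-1)^{\#\text{inversions}}$ turns these into $1-\varepsilon P_{j,j+1}$. So the logarithm of the norm is $-\varepsilon E_N+O_N(\varepsilon^2)$.

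By Lemma 6 and (7), this logarithm exceeds $N\log\kappa_1(-1+\varepsilon)$ by an amount in $[0,\frac{2\varepsilon}m\log m]$. Also $\log\kappa_1(-1+\varepsilon)=-\varepsilon\eta_m+O(\varepsilon^2)$. Divide by $\varepsilon$ and let $\varepsilon\downarrow0$. ∎

## 5. Asymptotic splitting and the proof of Theorem 2

An array in $\mathcal T_{m,n}$ has rows $1,\dots,n$. Row $\ell$ is a word in $[m]$ made of $m$ segments of length $\ell$. Merge rows $\ell-1$ and $\ell$ segment by segment, in the order
$$\underline{b_0}\,a_1\,\underline{b_1}\cdots a_{\ell-1}\,\underline{b_{\ell-1}},$$
where the letters of row $\ell$ are underlined. The rows must **interlace**: the occurrences of each colour alternate between the two rows, starting and ending in row $\ell$.

Equivalently, read the merged word with a *carrier*, a set of colours initially equal to $[m]$. The carrier drops each underlined letter and picks up each other letter. Interlacing says that it never drops an absent colour or picks up a present one. It ends empty.

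In segment $i$, the size of the carrier alternates between $k+1$ and $k$, where $k=m-i$. Its successive values, together with the letters, label one strip of a $k$-puzzle. This extends the slicing bijection of [9]: an array is a chain of triangular $k$-puzzles, for $k=m-1,\dots,0$, whose adjacent sides agree.

In particular, $|\mathcal T_{m,n}|\le\prod_kp_k(n)$. We show that the matching conditions cost little.

**Proposition 7 (asymptotic splitting).**
$$\log|\mathcal T_{m,n}|=\sum_{k=0}^{m-1}\log p_k(n)+O(n^{3/2}\log n).$$

Gauss's multiplication formula gives $\prod_kw_k=m\,\Gamma(1/m)^m/(2\pi)^{m-1}$. So Propositions 5 and 7 imply Theorem 2.

### Flattening a puzzle

Call a triangular puzzle **$K$-flat** if, along every interval of each side, the numbers of occurrences of any two colours differ by at most $2K$.

**Lemma 8.** For each integer $K\ge1$, at least $p_k(n)K^{-m}e^{-O(n^2/K)}$ of the $k$-puzzles of side $n$ are $K$-flat.

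*Proof.* Orient the edges of sizes $1,k,k+1$ along vectors $\xi,\xi',\xi+\xi'$. A puzzle has a height function $H$ with values in $\mathbb Z^m$, whose increments are the indicator vectors of the labels. It is unique up to a constant.

Call the hyperplanes $z_i-z_j\in K\mathbb Z$, for $i\neq j$, *walls*. Their reflections generate a dilated affine Weyl group, whose elements are coordinate permutations followed by integer translations. Let $\phi$ be the folding map onto its fundamental chamber $z_1\ge\dots\ge z_m\ge z_1-K$.

Two lattice points that differ by a $0/1$ vector are not strictly separated by any wall. They therefore lie in a common closed chamber, on which $\phi$ acts as one group element. Hence $\phi\circ H$ is the height function of a $k$-puzzle, and this puzzle is $K$-flat.

By averaging, we can choose the value of $H$ at a base vertex in $\{0,\dots,K-1\}^m$ so that only $O(n^2/K)$ vertices are sent to walls. This base value and the folded puzzle determine $\phi\circ H$, and hence determine those vertices.

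If $H(u)$ is known and lies on no wall, then $\phi\circ H$ determines $H$ at all neighbours of $u$. So the original puzzle is recovered once we also record its labels on the edges at the $O(n^2/K)$ wall vertices. Each folded puzzle thus has at most $K^me^{O(n^2/K)}$ preimages. ∎

### Removing defects

An **array with $d$ defects** consists of $n$ rows as above, together with an ordered list of swaps for each row, with $d$ swaps in all. A swap exchanges two adjacent, distinct letters in one segment. We require that row $\ell$ after its swaps interlaces with row $\ell+1$ before its swaps.

**Lemma 9.** There are at most $(mn^3)^d|\mathcal T_{m,n}|$ arrays with $d$ defects.

*Proof.* Consider the last swap in the highest row $\ell$ that has one. Say it changes $ba$ into $ab$. If $\ell=n$, delete it. Otherwise the merged word with row $\ell+1$ contains
$$\underline s\;a\;\underline c\;b\;\underline{s'}$$
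within one segment. If $c\notin\{a,b\}$, delete the swap. This preserves interlacing, since the order of the occurrences of each colour is unchanged.

In the other two cases, make the replacement
$$a\,\underline a\,b\,\underline{s'}\ \longmapsto\ b\,\underline{s'}\,a\,\underline a\quad(c=a),\qquad\quad
\underline s\,a\,\underline b\,b\ \longmapsto\ \underline b\,b\,\underline s\,a\quad(c=b).$$
Interlacing forces $s'\ne a$ in the first case and $s\ne b$ in the second. In each case the new carrier moves are legal and have the same net effect as the old ones. Delete the swap from row $\ell$, and give row $\ell+1$ the swap that restores its old word.

This step is reversible. Exactly one of the two newly swapped letters equals the lower letter between them, and its position identifies the case.

Repeat until the swap disappears. The original is determined by the resulting array with $d-1$ defects, the starting row, and the place where the swap disappeared. There are at most $n\cdot mn^2$ choices for the last two. ∎

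### Steering the carrier

**Lemma 10.** Let $S,S'$ be $k$-subsets of $[m]$. Let $u$ be a word that contains every colour and has $u_1\notin S$. Then a carrier starting at $S$ can pick up the letters of $u$ in order, dropping one letter after each, and end at $S'$.

*Proof.* Call a colour of $S'$ *locked* once its last occurrence in $u$ has been picked up. After picking up $u_j$, drop the next letter $u_{j+1}$ if it exists and is in the carrier. Such a letter is not locked. Otherwise drop any unlocked colour; there is one because the carrier has $k+1$ elements.

Every pickup is then legal. At the end the carrier contains $S'$, so it equals $S'$. ∎

### Proof of Proposition 7

Let $n$ be large, and put $K=\lceil\sqrt n\rceil$ and $J=m(4K+1)$. For each $k$, choose any $K$-flat $k$-puzzle of side $n-J$. We combine these puzzles into an array with defects.

For $\ell\le J$, take row $\ell$ to be $(12\cdots m)^\ell$. These rows interlace, because position $j$ of one row lies between positions $j$ and $j+m$ of the next. Each segment of row $J$ contains each colour $4K+1$ times.

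In row $J+\ell$, segment $m-k$ will consist of row $\ell$ of the chosen $k$-puzzle, followed by a *buffer* of $J$ letters. The segments of row $J$ are the initial buffers.

When row $J+\ell$ is produced, the carrier leaves the $k$-puzzle as a $k$-set $S_\ell$. It must enter the next puzzle as a prescribed $k$-set $S'_\ell$. For $k=0$, both sets are empty.

Suppose the current buffer contains every colour. Move its first letter outside $S_\ell$ to the front, using fewer than $J$ swaps. Lemma 10 then takes the carrier from $S_\ell$ to $S'_\ell$, and the dropped letters form the next buffer.

After $\ell$ steps, the content of the buffer has changed by $\sum_{j\le\ell}(\mathbf 1_{S_j}-\mathbf 1_{S'_j})$. By flatness, every coordinate of $\sum_j\mathbf 1_{S_j}$ and of $\sum_j\mathbf 1_{S'_j}$ is within $2K$ of $k\ell/m$. So each colour count changes by at most $4K$, and the buffer always contains every colour.

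The resulting array has at most $mnJ$ defects, and its rows determine the chosen puzzles. Lemmas 8 and 9 give
$$e^{-O(n^{3/2})}\prod_kp_k(n-J)\le\sum_{d\le mnJ}(mn^3)^d\,|\mathcal T_{m,n}|\le e^{O(n^{3/2}\log n)}|\mathcal T_{m,n}|.$$
Since $p_k(n)\le p_k(n-J)e^{O(nJ)}$, this proves Proposition 7, and with it Theorem 2. ∎
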